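\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\G}{\mathcal{G}}
\title{A Baik--Deift--Johansson theorem for Kronecker products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
Biane used normalized characters to find the limit shape of a random irreducible component in the Kronecker product of two balanced representations of $\Sym_n$, and \'Sniady found its Gaussian fluctuations. We prove that the longest rows of this component converge to the Airy ensemble, so that the first row obeys the Tracy--Widom law. The result extends to unbalanced diagrams, up to a threshold at which the product of their widths has order $n^{3/2}$, and the centering is explicit in free cumulants. It follows from a general theorem: a uniform version of approximate factorization of characters implies edge universality. The proof combines a bound on the genus expansion of characters with a contour integral.
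\end{abstract}

\section{Introduction}

\subsection{Background and notation}

For $\lambda\vdash n$, let $S^\lambda$ be the irreducible representation of $\Sym_n$, with character $\chi_\lambda$ and degree $f^\lambda$. The conjugate partition is $\lambda'$, and the \emph{width} of $\lambda$ is
\[
s(\lambda)=\max(\lambda_1,\lambda'_1)\ge\sqrt n .
\]
A sequence of diagrams is \emph{balanced} if $s(\lambda)=O(\sqrt n)$.

Throughout, $\bk=(k_1,\ldots,k_\ell)$ is a list of positive integers, with length $\ell$ and sum $k$. For $k\le n$, the \emph{normalized character} is
\[
\Ch_\bk(\lambda)=(n)_k\,\frac{\chi_\lambda(\bk\,1^{n-k})}{f^\lambda},
\qquad (n)_k=n(n-1)\cdots(n-k+1),
\]
and it is $0$ for $k>n$. On a single cycle it is given by Kerov's polynomial in the free cumulants $R_i=R_i(\lambda)$ (see \cite{Bi3}):
\[
\Ch_k=\sum_{g\ge0}\Sigma_{k,2g},\qquad \Sigma_{k,0}=R_{k+1},
\]
where $\Sigma_{k,2g}$ has weight $k+1-2g$. Goulden and Rattan \cite{GR} determined these graded pieces explicitly. We need to bound them, and their analogues for several cycles, when $k$ grows like a power of $n$. For this we use the following form of Stanley's character formula, due to F\'eray and \'Sniady \cite{Fe,FS}.

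Given $\alpha,\beta\in\Sym_k$, form the bipartite graph whose vertices are the cycles of $\alpha$ and of $\beta$, with an edge for each $i\le k$ joining the two cycles that contain $i$. Let $N_\lambda(\alpha,\beta)$ count the ways of sending the cycles of $\alpha$ to columns, and those of $\beta$ to rows, so that every edge goes to a box of $\lambda$.

\begin{theorem}\label{SF}
If $\gamma\in\Sym_k$ has cycle type $\bk$, then
\[
\Ch_\bk(\lambda)=\sum_{\alpha\beta=\gamma}\mathrm{sgn}(\alpha)\,N_\lambda(\alpha,\beta).
\]
For $\ell=1$, the terms whose graph has $k+1-2g$ vertices add up to $\Sigma_{k,2g}$.
\end{theorem}

\subsection{Random components and their longest rows}

Let $V=\bigoplus_\nu m_\nu S^\nu$ be a representation of $\Sym_n$. Its \emph{random component} is the partition $\nu$ chosen with probability $m_\nu f^\nu/\dim V$. Write $\chi_V(\bk)$ for the trace of a permutation of type $\bk\,1^{n-k}$, divided by $\dim V$. Then
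\begin{equation}\label{mean}
\E\,\Ch_\bk(\nu)=(n)_k\,\chi_V(\bk).
\end{equation}
A principal use of Kerov's polynomials is to recover the shape of $\nu$ from (\ref{mean}).

For the regular representation, the answer is known row by row. Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the \emph{Airy ensemble}, the determinantal point process with the Airy kernel. The law of $\mathfrak a_1$ is the GUE Tracy--Widom distribution. We write $\Rightarrow$ for convergence of finite-dimensional distributions. The next result is due to Baik, Deift and Johansson \cite{BDJ} for the first row, and is proved in general in \cite{BOO,Jo,Ok}.

\begin{theorem}\label{bdj}
For the regular representation,
$\bigl(n^{-1/6}(\nu_i-2\sqrt n)\bigr)_{i\ge1}\Rightarrow(\mathfrak a_i)_{i\ge1}$.
\end{theorem}

For general $V$, Biane \cite{Bi1,Bi2} obtained a limit shape when $\chi_V$ factorizes approximately over disjoint cycles. \'Sniady \cite{Sn} obtained Gaussian fluctuations from bounds on the cumulants of $\chi_V$. Both results apply to the Kronecker product $S^\lambda\otimes S^\mu$ of balanced diagrams, where the $m_\nu$ are the Kronecker coefficients. They concern statistics of bounded degree, which do not detect individual rows.

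The closest work on individual rows that we know is by Ahn \cite{Ah}. He obtained the Airy ensemble for certain tensor products of representations of unitary groups, using the multiplicativity of Schur generating functions. Those generating functions do not multiply under the Kronecker product, and we know of no earlier edge limit theorem for it.

\subsection{Outline of paper}

Our main result, Theorem~\ref{main} in Section 2, gives the Airy limit for Kronecker products. It rests on two further results. Theorem~\ref{general} is an edge counterpart of the theorems of Biane and \'Sniady, for arbitrary representations. Theorem~\ref{irred} is a uniform factorization estimate for irreducible characters.

In Section 3 we show that Theorem~\ref{bdj} holds unchanged for $S^\lambda\otimes S^\mu$ when $s(\lambda)s(\mu)=o(n^{7/6})$, and that the exponent is best possible. We also show that the threshold in Theorem~\ref{main} cannot be raised in the Plancherel regime. We do not determine the fluctuations at or beyond that threshold, and we do not treat the positivity conjecture of \cite{GR}. The three theorems are proved in Section 4.

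\section{The main result}

Choose a box $(i,j)$ of $\lambda$ uniformly at random, and put $X_\lambda=\lambda_i-\lambda'_j$. Thus $|X_\lambda|\le s(\lambda)$. For $\lambda,\mu\vdash n$, we take $X_\lambda$ and $X_\mu$ to be independent, and define
\begin{equation}\label{Kstar}
K^*_n(z)=\frac1z+\sum_{k\ge1}\frac{R_{k+1}(\lambda)\,R_{k+1}(\mu)}{n^{(3k+1)/2}}\,z^k .
\end{equation}
All partitions and representations below depend on $n$, which may tend to infinity along any subsequence.

\begin{theorem}\label{main}
Let $\nu$ be the random component of $S^\lambda\otimes S^\mu$. Suppose that, for some $t>0$:
\begin{enumerate}
\item[(a)] $s(\lambda)=o(n)$, $s(\mu)=o(n)$ and $\limsup n^{-3/2}s(\lambda)s(\mu)\le t$;
\item[(b)] $n^{-3/2}X_\lambda X_\mu$ converges in law to $X$, and $1<\E\,(t-X)^{-2}\le\infty$.
\end{enumerate}
Then
\[
K(z)=\frac1z+\E\,\frac{z}{1-Xz}
\]
has a unique critical point $\rho$ in $(0,1/t)$. Fix $\rho'\in(\rho,1/t)$, and put
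\[
e_n=\min_{0<z\le\rho'}K_n^*(z),\qquad \sigma^3=\E\,\frac{\rho}{(1-X\rho)^3}.
\]
Then $e_n\to K(\rho)$, and
\[
\left(\frac{\nu_i-e_n\sqrt n}{\sigma\,n^{1/6}}\right)_{i\ge1}\Rightarrow(\mathfrak a_i)_{i\ge1}.
\]
\end{theorem}

Under (a), the limit $X$ always exists along a subsequence, and $|X|\le t$. The inequality in (b) is therefore automatic for $t<1/2$.

To state the general theorem, let $u$ be a symmetric function of lists $\bk$. Its \emph{cumulants} $\kappa_u$ are defined by
\[
u(\bk)=\sum_P\prod_{B\in P}\kappa_u\bigl((k_i)_{i\in B}\bigr),
\]
where $P$ runs over the set partitions of $\{1,\ldots,\ell\}$. We call $u$ \emph{$(A,x)$-factorizing} if
\begin{equation}\label{fact}
|\kappa_u(\bk)|\le A^\ell\,(k/n)^{\ell-1}\,x^{k-\ell}\qquad\text{whenever }k\le n^{2/5}.
\end{equation}
For $u=\chi_V$, fixed $\bk$ and $x$ of order $n^{-1/2}$, this is the order of decay in \'Sniady's condition \cite{Sn}.

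\begin{theorem}\label{general}
Fix $A,t>0$. Let $V$ be a representation of $\Sym_n$, with random component $\nu$, such that $\chi_V$ is $(A,t/\sqrt n)$-factorizing. Suppose that
\[
K_n(z)=\frac1z+\sum_{1\le k\le n^{2/5}}\frac{\E\,\Ch_k(\nu)}{n^{(k+1)/2}}\,z^k
\]
converges coefficientwise to $K(z)$, and that some $\rho\in(0,1/t)$ satisfies
\begin{equation}\label{reg}
K'(\rho)=0,\qquad K''(\rho)>0,\qquad
\mathrm{Re}\,K(z)<K(\rho)\quad(|z|=\rho,\ z\ne\rho).
\end{equation}
Let $\rho_n$ be the critical point of $K_n$ that tends to $\rho$, and let $\sigma^3=\rho^2K''(\rho)/2$. Then
\[
\left(\frac{\nu_i-K_n(\rho_n)\sqrt n}{\sigma\,n^{1/6}}\right)_{i\ge1}\Rightarrow(\mathfrak a_i)_{i\ge1}.
\]
\end{theorem}

The coefficient of $z^k$ in $K_n$ has modulus at most $At^{k-1}$. Hence $K_n-K\to0$ locally uniformly in $|z|<1/t$, and $\rho_n$ exists, is unique and is real for large $n$.

Irreducible characters satisfy (\ref{fact}), with almost no loss in the constant multiplying the width. This precision is what produces the threshold in (b).

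\begin{theorem}\label{irred}
For every $\eps>0$ there is $A$ with the following property. For all large $n$, all $\lambda\vdash n$ and all $s\ge\max(s(\lambda),A\sqrt n)$, the function $\chi_{S^\lambda}$ is $(A,(1+\eps)s/n)$-factorizing.
\end{theorem}

\section{Special cases of the main result}

\subsection{Balanced and moderately unbalanced diagrams}

\begin{corollary}\label{bal}
Let $\nu$ be the random component of $S^\lambda\otimes S^\mu$. If $s(\lambda)s(\mu)=o(n^{4/3})$, then
\[
\left(n^{-1/6}\Bigl(\nu_i-2\sqrt n-\frac{R_3(\lambda)R_3(\mu)}{n^3}\Bigr)\right)_{i\ge1}\Rightarrow(\mathfrak a_i)_{i\ge1}.
\]
If $s(\lambda)s(\mu)=o(n^{7/6})$, and in particular if both diagrams are balanced, then $\nu$ satisfies the conclusion of Theorem~\ref{bdj}.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} with $t=1/2$ and $X=0$, so that $\rho=\sigma=1$. Put $\eta=n^{-3/2}s(\lambda)s(\mu)$. Proposition~\ref{genus} below gives $|R_{k+1}(\lambda)|\le Cn(Cs(\lambda))^{k-1}$, with $C$ absolute. Since $R_2=n$, we have, uniformly for $0<z\le\rho'$,
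\[
K_n^*(z)=z^{-1}+z+rz^2+O(\eta^2),\qquad r=n^{-7/2}R_3(\lambda)R_3(\mu)=O(\eta).
\]
Hence $e_n=2+r+O(\eta^2)$. In the first case $\eta^2\sqrt n=o(n^{1/6})$, and in the second $\eta\sqrt n=o(n^{1/6})$.
\end{proof}

The exponent $7/6$ cannot be improved. If $n=j^{12}$ and $\lambda=\mu$ has $j^5$ rows of length $j^7$, then $R_3=n(j^7-j^5)$, and the correction term is asymptotic to $n^{1/6}$.

The factors need not be irreducible, and their characters need not factorize.

\begin{corollary}
Let $W,W'$ be representations of $\Sym_n$, with independent random components $\lambda,\mu$. If $n^{-7/6}s(\lambda)s(\mu)\to0$ in probability, then $W\otimes W'$ satisfies the conclusion of Theorem~\ref{bdj}. So does the Kronecker product of any fixed number $m\ge2$ of balanced irreducible representations.
\end{corollary}

\begin{proof}
Choose $\eps_n\to0$ so that $s(\lambda)s(\mu)\le\eps_nn^{7/6}$ with probability tending to $1$. Corollary~\ref{bal} holds for every sequence of such pairs, and hence uniformly over them. Conditioning on $\lambda,\mu$ gives the first statement. Tensoring $W$ with the sign representation gives the same statement for columns. Thus $s(\nu)\le3\sqrt n$ with probability tending to $1$, and the second statement follows by induction on $m$.
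\end{proof}

\subsection{The critical scale}

Let $\lambda,\mu$ be rectangles with row lengths $q,q'=o(n)$, where $qq'\sim tn^{3/2}$. Then $X=t$, so (b) holds for every $t>0$, and
\[
\rho=\frac1{1+t},\qquad K(\rho)=2+t,\qquad \sigma=(1+t)^{2/3}.
\]
These agree with the constants for random words found by Johansson \cite{Jo}.

At the other extreme is the Plancherel regime $X=0$. Here (b) says $t<1$, and the theorem gives $\nu_1/\sqrt n\to2$ in probability. Beyond $t=1$ the first row can detach, as in the transition of Baik, Ben Arous and P\'ech\'e \cite{BBP}.

\begin{proposition}
For every $t>1$ there are $\lambda=\mu$ satisfying (a), with $X=0$, for which $\nu_1/\sqrt n\to t+1/t$ in probability.
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1)$, and put $q=\lfloor t^{1/2}n^{3/4}\rfloor$. Give $\lambda$ exactly $\lfloor\eta n/q\rfloor$ rows of length $q$, and put the other boxes in rows of length $\lfloor\sqrt n\rfloor$, the last possibly shorter. Then $X=t$ with probability $\eta^2$, and $X=0$ otherwise. Theorem~\ref{main} applies, so $\nu_1/\sqrt n$ tends in probability to
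\[
\min_{0<z<1/t}\left(\frac1z+(1-\eta^2)z+\frac{\eta^2z}{1-tz}\right).
\]
As $\eta\to0$, this decreases to $\inf_{0<z<1/t}(z^{-1}+z)=t+1/t$. Now let $\eta$ tend to $0$ sufficiently slowly with $n$.
\end{proof}

\section{Cumulants, contour integrals and the proof of the main result}

\subsection{Cumulants of characters}

We use the following consequence of the binomial theorem:
\begin{equation}\label{binom}
\binom{k+d}{d}\le(1+\delta)^k(1+1/\delta)^d\qquad(\delta>0).
\end{equation}
The first two propositions are in the spirit of the spanning-tree bounds for cumulants in \cite{Fe2}.

\begin{proposition}\label{product}
If $u$ is $(A,x)$-factorizing and $u'$ is $(A',x')$-factorizing, then $uu'$ is $(4AA',xx')$-factorizing.
\end{proposition}

\begin{proof}
Expand $u$ and $u'$ over set partitions $P$ and $P'$, and group the terms by the join $P\vee P'$. This shows that $\kappa_{uu'}$ is the sum of the terms in which $P\vee P'$ has one block. For such terms, $j=\ell-|P|$ and $j'=\ell-|P'|$ satisfy $j+j'\ge\ell-1$.

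Put $k_B=\sum_{i\in B}k_i$. By the weighted form of Cayley's formula, $k_B^{|B|-1}$ is the total weight of the rooted trees on $B$, where each vertex with parent $i$ has weight $k_i$. Counting rooted forests with $j$ edges therefore gives
\[
\sum_{|P|=\ell-j}\ \prod_{B\in P}k_B^{|B|-1}\le\binom\ell jk^j .
\]
Since $k\le n$, it follows that
\begin{align*}
|\kappa_{uu'}(\bk)|&\le(AA')^\ell(xx')^{k-\ell}\sum_{j+j'\ge\ell-1}\binom\ell j\binom\ell{j'}(k/n)^{j+j'}\\
&\le(4AA')^\ell(k/n)^{\ell-1}(xx')^{k-\ell}.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{falling}
For every $\eps>0$ there is $A$ such that, for large $n$, the functions $(n)_k/n^k$ and $n^k/(n)_k$ of $\bk$ are $(A,1+\eps)$-factorizing.
\end{proposition}

\begin{proof}
Assign to each $b\in\{1,\ldots,k\}$ a word in the letters $1,\ldots,b-1$, and let $d$ be the total length of the words. Then $n^k/(n)_k$ is the sum of $n^{-d}$ over all assignments. Similarly, $(n)_k/n^k$ is the sum of $(-n)^{-d}$ over the assignments in which every word has length at most $1$.

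Split $\{1,\ldots,k\}$ into intervals of lengths $k_1,\ldots,k_\ell$. Join two intervals when a word assigned in one has a letter in the other. Both sums factor over connected components, so each cumulant is the corresponding sum over connected assignments. These have $d\ge\ell-1$, and there are at most $\binom{k+d}dk^d$ of them for each $d$. By (\ref{binom}), for large $n$ and $k\le n^{2/5}$, both cumulants have modulus at most
\[
2(1+\eps)^k\bigl((1+1/\eps)k/n\bigr)^{\ell-1}.\qedhere
\]
\end{proof}

Each term in Theorem~\ref{SF} factors over the orbits of $\langle\alpha,\beta\rangle$, and these are unions of cycles of $\gamma$. So the cumulant of $\bk\mapsto\Ch_\bk(\lambda)$ is the sum over transitive pairs. A transitive pair is a connected bipartite map on an oriented surface, with $k$ edges and $\ell$ faces. If its genus is $g$, then it has
\[
v=k+2-\ell-2g
\]
vertices. Let $\kappa^{(g)}_\lambda(\bk)$ be the sum over transitive pairs of genus $g$. For $\ell=1$ this is $\Sigma_{k,2g}$.

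\begin{proposition}\label{genus}
For every $\eps>0$ there is $A$ such that, for all $\lambda\vdash n$, all $s\ge\max(s(\lambda),A\sqrt n)$, and all $\bk$ and $g$,
\[
|\kappa^{(g)}_\lambda(\bk)|\le A^\ell\,k^{\ell-1}\,n\,\bigl((1+\eps)s\bigr)^{k-\ell}\left(\frac{k^2}{2n}\right)^g .
\]
\end{proposition}

\begin{proof}
Choose $\delta\in(0,1)$ with $(1+\delta)^3\le1+\eps$. Then choose $\theta\in(0,1/8)$ with
\[
\sqrt\theta\le\delta,\qquad 81(1+1/\delta)^2\theta^{1/4}\le\tfrac12 .
\]
We take $A\ge1/\theta$, so that $\sqrt n\le\theta s$. Call an edge \emph{inner} if neither of its ends has degree $1$. We show that maps with few inner edges are rare, and that maps with many have small weight.

\emph{The number of maps.} There are at most $81^m(2m)^{2g}$ maps of genus $g$ with $m\ge1$ edges. To see this, root the map at a corner, and delete the edges of a spanning tree of the dual. A one-face map with $j\le m$ edges remains. The deleted edges are noncrossing chords of its face, so they can be restored from a word of length $2m$ in three letters. A tour around a spanning tree of the one-face map encodes that map by a word of length $2j$ in three letters, together with a matching of $4g$ half-edges. There are at most $(4g)^{2g}\le(2m)^{2g}$ such matchings.

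Now take a bipartite map with $k$ edges, of which $m\ge1$ are inner. It is obtained from a map of the same genus with $m$ edges by choosing one of two colourings, and distributing $k-m$ leaves among the $2m$ corners. If $m=0$, the map is one of at most two stars. Each isomorphism class comes from at most $\ell!\,k_1\cdots k_\ell\le k^\ell$ pairs with $\alpha\beta=\gamma$, since this bounds the order of the centralizer of $\gamma$. So the number of transitive pairs with given $g$ and $m$ is at most
\begin{equation}\label{count}
2k^\ell\,81^m(2k)^{2g}\binom{k+2m}{2m}.
\end{equation}

\emph{The weight of a map.} Given an assignment counted by $N_\lambda(\alpha,\beta)$, let $H$ be the set of vertices sent to a row or column of index at most $\sqrt n$. Every box $(i,j)$ has $ij\le n$, so $H$ meets every edge.

Fix $H$. Place one edge, in at most $n$ ways, and then place the other vertices along a spanning tree. Each has at most $s$ positions, and at most $\theta s$ if it lies in $H$. This gives at most $ns^{v-2}\theta^{|H|-2}$ assignments.

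If $e(H)$ edges have both ends in $H$, then $e(H)+\sum_{w\notin H}\deg w=k$. Therefore
\[
m\le e(H)+2\sum_{w\notin H}(\deg w-1)\le2(k-v+|H|),
\]
so $|H|\ge m/2-\ell-2g+2$. Write $\theta^{|H|}=\theta^{|H|/2}\theta^{|H|/2}$, apply this inequality to one factor, and sum the other over all sets $H$. Since $v\le k+1$, we obtain
\begin{equation}\label{weight}
N_\lambda(\alpha,\beta)\le ns^{k-\ell-2g}\,\theta^{m/4-\ell/2-g-1}(1+\delta)^{k+1}.
\end{equation}

Multiply (\ref{count}) by (\ref{weight}), apply (\ref{binom}), and sum the geometric series in $m$. The result is
\[
|\kappa^{(g)}_\lambda(\bk)|\le8\,\theta^{-1-\ell/2}\,k^\ell(1+\delta)^{2k}\,ns^{k-\ell}\left(\frac{4k^2}{\theta s^2}\right)^g .
\]
Finally, $k\le(1+\delta)^k/\delta$ and $4/(\theta s^2)\le4\theta/n\le1/(2n)$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{irred}.}
Sum Proposition~\ref{genus} over $g$. This shows that $n^{-k}\Ch_\bk(\lambda)$ is $(2A,(1+\eps)s/n)$-factorizing. Multiply by $n^k/(n)_k$, and use Propositions~\ref{product} and~\ref{falling}. Since $\eps$ is arbitrary, the theorem follows.\hfill$\Box$

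\subsection{From cumulants to the longest rows}

We study the rows through moments of their Laplace transform, following Okounkov \cite{Ok}. Computing these moments by contour integrals of a character generating function is also the approach of Ahn \cite{Ah}. Here we control the character only on permutations of small support, so a truncation is needed.

Put $\vs(\tau)=e^{\tau/2}-e^{-\tau/2}$, and define the entire function
\[
F_\nu(\tau)=1+\vs(\tau)^2\sum_{(i,j)\in\nu}e^{\tau(j-i)} .
\]
For $\tau>0$, summing along rows gives
\begin{equation}\label{rows}
F_\nu(\tau)=\vs(\tau)\sum_{i\ge1}e^{\tau(\nu_i-i+1/2)} .
\end{equation}
Regard the Schur function $s_\nu$ as a polynomial in the power sums $p=(p_1,p_2,\ldots)$. We use the standard vertex operator identity (see \cite{LT})
\begin{equation}\label{vertex}
F_\nu(\tau)\,s_\nu(p)=[z^0]\exp\Bigl(\sum_{k\ge1}\frac{\vs(k\tau)}k\,p_kz^{-k}\Bigr)\,
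s_\nu\bigl((p_k+\vs(k\tau)z^k)_{k\ge1}\bigr).
\end{equation}
By the Frobenius formula,
\begin{equation}\label{Phi}
\Phi(p):=\E\,\frac{n!}{f^\nu}\,s_\nu(1+p_1,p_2,p_3,\ldots)
=\sum_{\bk}\frac{\E\,\Ch_\bk(\nu)}{\ell!}\prod_{i=1}^\ell\frac{p_{k_i}}{k_i},
\end{equation}
where the empty list contributes $1$.

\begin{proposition}\label{integral}
For complex $\tau_1,\ldots,\tau_m$,
\begin{equation}\label{int}
\E\prod_{j=1}^mF_\nu(\tau_j)=\oint\!\cdots\!\oint\Phi(p)\prod_{i<j}Q_{ij}\prod_{j=1}^m
e^{\sqrt n\,\vs(\tau_j)/z_j}\frac{dz_j}{2\pi\mathrm i\,z_j}.
\end{equation}
The contours are circles about $0$ with $|z_j/z_i|>e^{(|\tau_i|+|\tau_j|)/2}$ for $i<j$, and
\[
p_k=n^{-k/2}\sum_{j=1}^m\vs(k\tau_j)z_j^k,\qquad
Q_{ij}=1+\frac{\vs(\tau_i)\vs(\tau_j)\,z_iz_j}{(z_j-z_ie^{(\tau_i+\tau_j)/2})(z_j-z_ie^{-(\tau_i+\tau_j)/2})}.
\]
\end{proposition}

\begin{proof}
Start from $s_\nu(1,0,0,\ldots)=f^\nu/n!$. Apply (\ref{vertex}) with $\tau=\tau_j$ and $z=z_j/\sqrt n$, for $j=1,\ldots,m$ in turn. The exponential at step $j$ is $e^{\sqrt n\vs(\tau_j)/z_j}$ times the product over $i<j$ of
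\[
\exp\sum_{k\ge1}\frac{\vs(k\tau_i)\vs(k\tau_j)}k\,(z_i/z_j)^k=Q_{ij}.
\]
These series converge absolutely on the contours, so each constant term is the stated integral. Now take expectations and use (\ref{Phi}).
\end{proof}

\noindent{\bf Proof of Theorem~\ref{general}.}
Put $M=\lfloor n^{2/5}\rfloor$, and fix $\rho<\rho_0<\rho_1<\rho_2<1/t$. We assume that $n$ is large. The positive constants $c,C$ are independent of $n$, and may change from line to line.

\medskip\noindent\emph{Step 1. Replacing $\Phi$ by an exponential.}
Let $\kappa$ denote the cumulants of $\E\,\Ch_\bk(\nu)$. Choose $\eps>0$ with $(1+\eps)e^\eps t\le1/\rho_2$. By (\ref{mean}) and Propositions~\ref{product} and~\ref{falling}, the function $n^{-k}\E\,\Ch_\bk(\nu)$ is $(C,(1+\eps)t/\sqrt n)$-factorizing. Since $k^{\ell-1}\le\ell!\,\eps^{1-\ell}e^{\eps k}$, we get
\begin{equation}\label{kappa}
|\kappa(\bk)|\le\ell!\,C^\ell\,n^{1+(k-\ell)/2}\rho_2^{-k}\qquad(k\le M).
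\end{equation}
Define the polynomial
\[
\Psi(p)=\sum_{\bk:\ 1\le k\le M}\frac{\kappa(\bk)}{\ell!}\prod_{i=1}^\ell\frac{p_{k_i}}{k_i}.
\]
Give $p_k$ weight $k$. By the exponential formula, $\Phi$ and $e^\Psi$ agree in all weights up to $M$.

Fix $m$, and take $p$ as in Proposition~\ref{integral}, with $|z_j|\le\rho_0$ and $|\tau_j|\le\tau\le n^{-1/10}$. Then $|p_k|/k\le m\tau\rho_1^kn^{-k/2}$. By (\ref{kappa}), the lists of length $\ell$ contribute at most $n(C\tau/\sqrt n)^\ell$ to $|\Psi|$. The total over $\ell\ge2$ is $O(\tau^2)$. Writing out the terms with $\ell=1$, we find
\begin{equation}\label{exponent}
\Psi(p)+\sum_j\frac{\sqrt n\,\vs(\tau_j)}{z_j}
=\sqrt n\sum_j\int_{-\tau_j/2}^{\tau_j/2}K_n(z_je^x)\,dx+O(\tau^2).
\end{equation}

Let $I(\tau_1,\ldots,\tau_m)$ be the right side of (\ref{int}), with $e^\Psi$ in place of $\Phi$. Then, as $u\to0$,
\begin{equation}\label{jet}
\E\prod_jF_\nu(u\tau_j)=I(u\tau_1,\ldots,u\tau_m)+O(u^{M+1}).
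\end{equation}
Indeed, every term of $\Phi-e^\Psi$ has total degree greater than $M$ in the $z_j$, and each $Q_{ij}$ is homogeneous of degree $0$. A nonzero contribution to the difference of the integrals must therefore use more than $M$ factors $\vs(u\tau_j)/z_j$ from the exponentials.

\medskip\noindent\emph{Step 2. A bound on the width.}
Take $m=1$, $|z_1|=\rho$ and $|\tau|=n^{-1/10}$. By (\ref{exponent}), $|I(\tau)|\le e^{CM}$. By (\ref{jet}), the function $(I(\tau)-1)/\vs(\tau)^2$ is analytic in $|\tau|\le n^{-1/10}$, and its Taylor series agrees with that of $\E\sum_{(i,j)\in\nu}e^{\tau(j-i)}$ through order $M-2$.

Let $J$ be the largest even integer not exceeding $M-2$. Cauchy's estimate gives
\[
\E\sum_{(i,j)\in\nu}(j-i)^J\le J!\,n^{J/10}e^{CM}\le(C\sqrt n)^J .
\]
Some box has $|j-i|=s(\nu)-1$. So there is $L=O(\sqrt n)$ with $\E\,s(\nu)^J\le(L/2)^J$. For the event $\G=\{s(\nu)\le L\}$, it follows that
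\begin{equation}\label{tail}
\E\bigl[s(\nu)^h;\G^c\bigr]\le2^{-J}L^h\qquad(0\le h\le J).
\end{equation}
In particular, $\G$ has probability tending to $1$.

\medskip\noindent\emph{Step 3. Removing the truncation.}
Fix $T_1,\ldots,T_m>0$, with sum $T$. Put $N=\sigma n^{1/6}$ and $\tau_j=T_j/N$, and use the circles $|z_j|=\rho_ne^{2jT/N}$. These are admissible for $(u\tau_1,\ldots,u\tau_m)$ whenever $|u|\le2$. On them the $Q_{ij}$ are uniformly bounded, because each factor in their denominators has modulus at least $c/N$. So (\ref{exponent}) gives
\[
|I(u\tau_1,\ldots,u\tau_m)|\le e^{Cn^{1/3}}\qquad(|u|\le2).
\]
Next, $F_\nu(\tau)$ is a signed sum of $4n+1$ exponentials $e^{a\tau}$ with $|a|\le s(\nu)$. Hence
\[
\Bigl|[u^h]\prod_jF_\nu(u\tau_j)\Bigr|\le(5n)^m\,\frac{(Ts(\nu)/N)^h}{h!}.
\]
Let $Y_\nu$ be the sum of these Taylor coefficients over $0\le h\le J$. Since $L/N=O(n^{1/3})$, each of the following is at most $2^{-J}e^{Cn^{1/3}}$:
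\[
\bigl|\E Y_\nu-I(\tau_1,\ldots,\tau_m)\bigr|,\qquad
\E\bigl[|Y_\nu|;\G^c\bigr],\qquad
\max_{\nu\in\G}\Bigl|Y_\nu-\prod_jF_\nu(\tau_j)\Bigr|.
\]
The first bound follows from (\ref{jet}) and Cauchy's estimate on $|u|=2$. The second follows from (\ref{tail}). The third follows by summing the coefficient bound over $h>J$, using $1\le2^{h-J}$. Therefore
\begin{equation}\label{approx}
\E\Bigl[\prod_jF_\nu(\tau_j);\G\Bigr]=I(\tau_1,\ldots,\tau_m)+O\bigl(e^{-cn^{2/5}}\bigr).
\end{equation}

\medskip\noindent\emph{Step 4. The saddle point.}
Let $\phi_n(x)=K_n(\rho_ne^x)-K_n(\rho_n)$. Near $0$ we have $\phi_n(x)=\sigma_n^3x^2+O(|x|^3)$, uniformly in $n$, where $\sigma_n\to\sigma$. For real $a=O(1/N)$ and $|b|\le\pi$, this gives
\begin{equation}\label{descent}
\mathrm{Re}\,\phi_n(a+\mathrm ib)\le Ca^2-cb^2 .
\end{equation}
For small $b$ we use the Taylor expansion, and for the remaining $b$ we use (\ref{reg}) and the uniform convergence of $K_n$.

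Substitute $z_j=\rho_ne^{w_j/N}$, where $\mathrm{Re}\,w_j=2jT$ and $|\mathrm{Im}\,w_j|\le\pi N$. For fixed $w_j$,
\[
\sqrt n\int_{-\tau_j/2}^{\tau_j/2}\phi_n(w_j/N+x)\,dx\longrightarrow T_jw_j^2+T_j^3/12 .
\]
By (\ref{descent}), the real part of the left side is at most $C-c(\mathrm{Im}\,w_j)^2$ on the whole contour.

Put $x_i=(\nu_i-i+\frac12-K_n(\rho_n)\sqrt n)/N$. Multiply (\ref{approx}) by
\[
\prod_je^{-\tau_jK_n(\rho_n)\sqrt n}/\vs(\tau_j)=e^{O(n^{1/3})}.
\]
From (\ref{rows}), (\ref{exponent}) and dominated convergence, we obtain
\begin{multline}\label{limit}
\E\Bigl[\prod_{j=1}^m\sum_{i\ge1}e^{T_jx_i};\G\Bigr]\longrightarrow\\
\int\!\cdots\!\int\prod_{i<j}\frac{(w_j-w_i)^2-(T_i-T_j)^2/4}{(w_j-w_i)^2-(T_i+T_j)^2/4}
\prod_{j=1}^m\frac{e^{T_jw_j^2+T_j^3/12}}{T_j}\,\frac{dw_j}{2\pi\mathrm i},
\end{multline}
where $w_j$ runs over the line $\mathrm{Re}\,w_j=2jT$. This limit does not depend on $V$.

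\medskip\noindent\emph{Step 5. Identifying the limit.}
Let $\xi_n=\sum_i\delta_{x_i}$ on $\G$, and $\xi_n=0$ otherwise. By (\ref{limit}), the Laplace transforms of the moment measures $\E\,\xi_n^{\otimes m}$ converge on $(0,\infty)^m$. By the continuity theorem for Laplace transforms, these measures converge vaguely to limits $\mathcal M_m$ that do not depend on $V$. Thus $(\xi_n)$ is tight in the vague topology. All moments are bounded, so every subsequential limit has moment measures $\mathcal M_m$.

The regular representation satisfies our hypotheses, with $A=1$, $t=1/2$, $K_n(z)=z^{-1}+z$ and $\rho=\sigma=1$. So Theorem~\ref{bdj} shows that the $\mathcal M_m$ are the moment measures of the Airy ensemble. They determine its law, since its number of points in a bounded set has exponential moments (see \cite{So}). Hence $\xi_n$ converges to the Airy ensemble for every $V$ in the theorem.

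By (\ref{limit}) we also have $\E\,\xi_n([x,\infty))\le Ce^{-x}$, so no point escapes to $+\infty$. It follows that $(x_i)\Rightarrow(\mathfrak a_i)$. For fixed $i$, the shift $(i-\frac12)/N$ tends to $0$, and the proof is complete.\hfill$\Box$

\subsection{The Kronecker product}

\noindent{\bf Proof of Theorem~\ref{main}.}
We check the hypotheses of Theorem~\ref{general}, beginning with (\ref{reg}). We have
\[
z^2K'(z)=-1+\E\Bigl(\frac z{1-Xz}\Bigr)^2 .
\]
On $(0,1/t)$ this increases strictly from $-1$ to $\E(t-X)^{-2}-1>0$. So it has a unique zero $\rho$, and differentiation gives $\rho^2K''(\rho)=2\sigma^3>0$. For real $|x|\le t$, the map $z\mapsto z/(1-xz)$ sends $|z|=\rho$ to a circle symmetric about the real axis, whose rightmost point is the image of $\rho$. Also $\mathrm{Re}\,z^{-1}<\rho^{-1}$ for $|z|=\rho$, $z\ne\rho$. This proves (\ref{reg}).

Increase $t$ slightly, keeping $t\rho'<1$, so that $s(\lambda)s(\mu)\le tn^{3/2}$ for large $n$. We may suppose that $s(\lambda)\ge s(\mu)$. Put
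\[
s_1=\max\bigl(s(\lambda),\,t^{1/2}n^{3/4}\bigr),\qquad s_2=tn^{3/2}/s_1 .
\]
Then $s_1\ge s(\lambda)$ and $s_2\ge s(\mu)$. Both $s_1/\sqrt n$ and $s_2/\sqrt n$ tend to infinity, the latter because $s_1=o(n)$. Choose $\eps>0$ so that $t'=(1+\eps)^2t$ satisfies $t'\rho'<1$. By Theorem~\ref{irred} and Proposition~\ref{product}, the function $\chi_{S^\lambda\otimes S^\mu}=\chi_{S^\lambda}\chi_{S^\mu}$ is $(4A^2,t'/\sqrt n)$-factorizing.

Next we find the limit of $K_n$. Fix $k\ge2$, and apply Theorem~\ref{SF} to a $k$-cycle. The two stars contribute $\sum_i\lambda_i^k+(-1)^{k-1}\sum_j(\lambda'_j)^k$. Any other tree contains a path with three edges. Placing the two end edges of that path first bounds its weight by $n^2s_1^{k-3}$. Maps of positive genus have weight at most $ns_1^{k-3}$. The mixed terms in the expansion of $n\E X_\lambda^{k-1}=\sum_{(i,j)\in\lambda}(\lambda_i-\lambda'_j)^{k-1}$ are also $O(n^2s_1^{k-3})$, since $\sum_{i,j}\lambda_i\lambda'_j=n^2$. Hence
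\[
\Ch_k(\lambda)=n\,\E X_\lambda^{k-1}+o(ns_1^{k-1}),
\]
and similarly for $\mu$. The case $k=1$ is exact. Therefore
\[
[z^k]K_n(z)=\frac{\Ch_k(\lambda)\Ch_k(\mu)}{(n)_k\,n^{(k+1)/2}}\longrightarrow\E X^{k-1}=[z^k]K(z),
\]
and Theorem~\ref{general} applies.

It remains to compare the centerings. Proposition~\ref{genus} gives
\[
|R_{k+1}(\lambda)|\le An\bigl((1+\eps)s_1\bigr)^{k-1},\qquad
|\Ch_k(\lambda)-R_{k+1}(\lambda)|\le Ak^2\bigl((1+\eps)s_1\bigr)^{k-1},
\]
the first for all $k$ and the second for $k\le n^{2/5}$. The same holds for $\mu$, with $s_2$. For $k\le n^{2/5}$ we also have $n^k/(n)_k=1+O(k^2/n)$. So the coefficient of $z^k$ in $K_n-K_n^*$ is $O(k^2t'^{\,k}/n)$ in this range, and $O(t'^{\,k})$ beyond it. Thus (\ref{Kstar}) converges for $0<|z|\le\rho'$, and $K_n-K_n^*=O(1/n)$ there.

The function $K$ has its unique minimum on $(0,\rho']$ at $\rho$. Hence, for large $n$, the minimum of $K_n$ on that interval is $K_n(\rho_n)$. We conclude that $e_n=K_n(\rho_n)+O(1/n)$, which proves the theorem.\hfill$\Box$

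\end{document}
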